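\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\title[Fano variety of index 2 and degree 2]
{New Mori structures on a three-dimensional Fano variety of index 2 and degree 2.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\MS}{{\mathcal{MS}}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{abstract}
We show that every smooth quartic double solid $X$ has uncountably many Mori
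structures other than $X$ itself and its pencils of hyperplane sections. A
general $X$ is birational to a two-parameter family of Fano threefolds of
degree $9/2$, to a one-parameter family of new del Pezzo fibrations of degree 2,
and to a del Pezzo fibration of degree 1. Its group of birational automorphisms
is not generated by the previously known types of maps. Thus the description of
Mori structures found for the double Veronese cone, and for double spaces of
index 2 in higher dimensions, fails for the quartic double solid, even up to
birational automorphisms.
\end{abstract}

\maketitle

\section{Preliminaries.}
\label{sec1}

We work over $\CC$. Let $X$ be a smooth Fano threefold of index 2 and degree 2,
that is, a {\it quartic double solid}
$$
X=\{w^2=F(x_0,x_1,x_2,x_3)\}\subset\PP(1,1,1,1,2),
$$
where $B=\{F=0\}\subset\PP^3$ is a smooth quartic. If $H$ is the pull-back of a
plane, then $\Pic(X)=\ZZ H$, $K_X=-2H$ and $H^3=2$. The group $\Aut(X)$ is
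finite.

Mori fibrations are $\QQ$-factorial and terminal, of relative Picard rank 1.
As in \cite{Grin}, two of them define the same {\it Mori structure} if they are
isomorphic Fano varieties, or if their bases have positive dimension and some
birational map between the total spaces induces a birational map between the
bases. We write $\MS(X)$ for the set of Mori structures birational to $X$. In
particular, fibrations that differ by an element of $\Bir(X)$ are identified.

The planes through a line in $\PP^3$ give a pencil in $|H|$, and hence a Mori
fibration in del Pezzo surfaces. Its degree is 2 for a general line and 3 for a
bitangent of $B$. We call these structures, together with $X$ itself,
{\it classical}. By an {\it $n$-parameter family} of structures we mean the
image of a map with finite fibers from an $n$-dimensional constructible set to
$\MS(X)$.

\begin{theorem}
\label{main1}
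For every smooth quartic double solid $X$, the set $\MS(X)$ contains a
two-parameter family of non-classical structures. If $X$ is general, then
$\MS(X)$ contains:
\begin{itemize}
\item[i)] a two-parameter family of Fano threefolds
$Z_{3,3}\subset\PP(1,1,1,1,1,2)$, with $(-K_Z)^3=9/2$ and with two singular
points, of types $\frac12(1,1,1)$ and $cD_4$;
\item[ii)] a one-parameter family of non-classical fibrations over $\PP^1$ in
del Pezzo surfaces of degree 2;
\item[iii)] a fibration over $\PP^1$ in del Pezzo surfaces of degree 1.
\end{itemize}
\end{theorem}

The new structures give new birational automorphisms.

\begin{theorem}
\label{main2}
Let $X$ be a general quartic double solid. Let $G\subset\Bir(X)$ be the normal
subgroup generated by $\Aut(X)$, by all Sarkisov links from $X$ to itself, and
by all maps that preserve some pencil in $|H|$. Then $\Bir(X)/G$ surjects onto a
free product of infinitely many groups of order 2.
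\end{theorem}

Grinenko \cite{Grin} proved that the only Mori structures on a smooth Fano
threefold of index 2 and degree 1 are the variety itself and its
half-anticanonical pencils. Pukhlikov \cite{Pukh} proved that on a general
double space of index 2 and dimension at least 5 every rationally connected
fibration is a pencil of hyperplane sections; for the uniqueness of the Fano
model, see \cite{Pukh2}. The quartic double solid is the next case after the
first result and the three-dimensional case of the second. It is not rational
\cite{Voi}, but neither $\MS(X)$ nor $\Bir(X)$ has been determined. A
description of $\Bir(X)$ was announced at the Warsaw congress and never proved;
see \cite[\S0.5]{Pukh}. The classical structures are discussed in \cite{Grin2},
and we know of no others in the literature. The known birational automorphisms
are the fiberwise maps of these pencils and the links centered at a point or at
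a twisted cubic (for the latter, see \cite{CM}). They all lie in $G$.

Our theorems show that the answer suggested by \cite{Grin} and \cite{Pukh} is
wrong here for the Fano models and for the fibrations, and that the known maps
do not generate $\Bir(X)$. We do not claim that our list of structures is
complete.

The idea is to write $F=q^2-4f$, where $q$ is a quadric and $f$ is a quartic
with a very bad singular point. The ten coefficients of $q$ turn out to be
enough to do this for a general $F$. The fibers in ii) and iii) are then
rational quartic surfaces with an elliptic double point, of the kinds found by
M.~Noether \cite{Noe}. The equations of $Z$ come from an unprojection in the
style of \cite{CoMe}; quasi-smooth members of the family $Z_{3,3}$ appear in
\cite{BCZ}. The proof of theorem \ref{main2} follows the method of \cite{BLZ}
and \cite{BY}, with the genus of the center of a link replaced by a count of
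bad fibers.

In section \ref{sec2} we find the normal forms of $F$. Section \ref{sec3}
constructs the fibrations, and section \ref{sec4} distinguishes them from the
classical ones and from each other. Section \ref{sec5} treats the Fano models
and section \ref{sec6} the group $\Bir(X)$. The theorems are deduced in section
\ref{sec7}.

\section{Normal forms and special flags.}
\label{sec2}

Let $V_d$ be the space of forms of degree $d$ in $x_0,\ldots,x_3$. If
$F=q^2-4f$ with $q\in V_2$ and $f\in V_4$, the substitution $w=2u+q$ turns the
equation of $X$ into
\begin{equation}
\label{X_eq}
u^2+qu+f=0.
\end{equation}

\begin{lemma}
\label{isol}
The surface $\{f=0\}\subset\PP^3$ has only isolated singularities. In
particular, $f$ is irreducible.
\end{lemma}
\noindent{\bf Proof.} A curve on which $df=0$ would meet $\{q=0\}$. Setting
$u=0$ at a point of intersection gives a singular point of $X$. \qed

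\medskip

\noindent{\bf Flags.} A {\it flag} is a pair $(P,S)$, where $P\in X$ lies
outside the ramification divisor and $P\in S\in|H|$. Choose coordinates such
that $P$ lies over $(1:0:0:0)$ and $S=\{x_3=0\}$. There is a unique $q\in V_2$
such that $w-q$ vanishes to order at least 3 at $P$: it is given by the Taylor
polynomial of $w/x_0^2$. For this $q$ we have $q(1,0,0,0)\ne0$ and
$$
f=x_0f_3(x_1,x_2,x_3)+f_4(x_1,x_2,x_3),\qquad \deg f_i=i.
$$
A bar over a form in $x_1,x_2,x_3$ denotes its restriction to $x_3=0$. We say
that the flag is
\begin{itemize}
\item {\it of type I} if $\bar f_3\ne0$ and $\bar f_3$ divides $\bar f_4$;
\item {\it of type II} if $\bar f_3=0$ and $f_3\ne0$.
\end{itemize}
Flags of these types are called {\it special}. They form a constructible set.
Geometrically, $S$ contains three, respectively four, of the twelve lines
through $P$, counted with multiplicities.

By rescaling $x_0$ and adding to it a linear form in $x_1,x_2,x_3$, we bring
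(\ref{X_eq}) to the form
\begin{align}
u^2+u(x_0^2+x_0l+k)+x_0a+x_3b&=0,\quad \bar a\ne0, &&\text{for type I},
\label{I_eq}\\
u^2+u(x_0^2+k)+x_0x_3h+g&=0,\quad h\ne0, &&\text{for type II}.
\label{II_eq}
\end{align}
Here $l,k,h,a,b,g$ are forms in $x_1,x_2,x_3$ of degrees $1,2,2,3,3,4$.

\begin{lemma}
\label{f3}
There is no point of $\PP^2$ at which $df_3=df_4=0$. If $f_3\ne0$, then $f_3$
and $f_4$ are coprime, and $P$ belongs to only finitely many special flags.
There are only finitely many points $P$ with $f_3=0$.
\end{lemma}
\noindent{\bf Proof.} A point with $df_3=df_4=0$ gives a singular line of
$\{f=0\}$. If $f_3\ne0$, a common factor makes $f$ reducible. Both contradict
lemma \ref{isol}. So for $f_3\ne0$ the scheme $\{f_3=f_4=0\}$ is finite, with
tangent spaces of dimension at most 1, and only finitely many lines meet it in
length at least 2.

If $f_3=0$, we may assume that $q=x_0^2+k$. Then $x_0\mapsto-x_0$ is an
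automorphism of $X$, and its isolated fixed point in $\PP^3$ is the image of
$P$. Since $\Aut(X)$ is finite, the last claim follows. \qed

\medskip

\noindent{\bf A general double solid.} Consider three subspaces of $V_4$. The
first two are
$$
N_1=\{x_0a+x_3b\},\qquad N_2=\{x_0x_3h+g\},
$$
of dimensions 20 and 21. The third, $N_3$, is spanned by the monomials of weight
at least 6 for $wt(x_0,x_1,x_2,x_3)=(0,1,2,3)$.

\begin{proposition}
\label{dom}
For $i=1,2,3$, the morphism
$$
\mu_i:GL_4\times V_2\times N_i\to V_4,\qquad
(\gamma,q,f)\mapsto(q^2-4f)\circ\gamma,
$$
is dominant.
\end{proposition}
\noindent{\bf Proof.} Put $\partial_j=\partial/\partial x_j$. The image of the
differential of $\mu_i$ at $(1,q,f)$ is
$$
T=qV_2+N_i+\langle x_m\partial_jf:\ 0\le m,j\le3\rangle .
$$
It suffices to find one pair $(q,f)$ with $T=V_4$.

\smallskip

\noindent{\it The case $i=1$.} Take $q=x_0^2+x_2^2$ and $f=x_0x_1^3+x_3x_2^3$.
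Modulo $qV_2+N_1$, every quartic is congruent to a form in $x_1,x_2$. Since
$\partial_0f=x_1^3$ and $\partial_3f=x_2^3$, the space $T$ contains $x_1^4$,
$x_1^3x_2$, $x_1x_2^3$ and $x_2^4$. It also contains
$3qx_1^2-x_0\partial_1f=3x_1^2x_2^2$.

\smallskip

\noindent{\it The case $i=2$.} Take $q=x_0^2$ and
$f=x_1^4+x_2^4+x_0x_1x_2x_3$. The monomials outside $qV_2+N_2$ are
$$
x_0x_1^3,\quad x_0x_2^3,\quad x_0x_1^2x_2,\quad x_0x_1x_2^2 .
$$
Modulo $qV_2$, they are proportional to $x_0\partial_1f$, $x_0\partial_2f$,
$x_1\partial_3f$ and $x_2\partial_3f$.

\smallskip

\noindent{\it The case $i=3$.} Take $q=x_0^2$ and
$f=x_1^3x_3+x_1^2x_2^2+x_0x_2^3$. The monomials outside $qV_2+N_3$ are
$$
x_0x_1^3,\quad x_1^4,\quad x_1^3x_2,\quad x_0x_1^2x_2,\quad x_0x_1x_2^2,\quad
x_0x_1^2x_3 .
$$
The first three are multiples of $\partial_3f=x_1^3$. The other three are
obtained in turn from
\begin{gather*}
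x_0\partial_2f=2x_0x_1^2x_2+3x_0^2x_2^2,\qquad
x_1\partial_2f=2x_1^3x_2+3x_0x_1x_2^2,\\
x_0\partial_1f=3x_0x_1^2x_3+2x_0x_1x_2^2 .
\end{gather*}
So $T=V_4$ in each case. \qed

\begin{corollary}
\label{count}
Let $X$ be general. The flags of type I with $\bar f_3$ square-free form a set
of dimension at least 2. The flags of type II form a set of dimension at
least 1.
\end{corollary}
\noindent{\bf Proof.} Restrict $\mu_1$ and $\mu_2$ to the dense open sets where
$q(1,0,0,0)\ne0$ and where $\bar a$ is square-free, respectively $h\ne0$. The
fiber over a general $F$ has dimension $16+10+\dim N_i-35$. This is 11 for
$i=1$ and 12 for $i=2$.

A point $(\gamma,q,f)$ of the fiber gives a flag of the required type, and it is
determined by this flag and by $\gamma$. The stabilizer in $GL_4$ of a point and
a plane through it has dimension 11. This settles type II. For type I, the flag
also determines the line $\{x_0=x_3=0\}$, which is the only component of
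$\{f=x_3=0\}$ that misses $(1:0:0:0)$. The stabilizer of the point, the plane
and this line has dimension 9. \qed

\medskip

\noindent{\bf An arbitrary double solid.} We now specialize. The point is that
the special flags cannot all escape to the ramification divisor.

\begin{proposition}
\label{every}
On every smooth $X$, the special flags form a set of dimension at least 2.
\end{proposition}
\noindent{\bf Proof.} In the total space of the family of all smooth quartic
double solids, let $\mathcal D$ be the closure of the set of points that belong
to special flags. By corollary \ref{count} and lemma \ref{f3}, a general fiber
of $\mathcal D$ has dimension at least 2. By properness,
$\dim(\mathcal D\cap X)\ge2$ for every $X$.

Work over an affine chart of $\PP^3$. For a point $P=(p,w_0)\in X$ and
$v\in\CC^3$, write
$$
F(p+sv)=w_0^2+sF_1(v)+s^2F_2(v)+s^3F_3(v)+s^4F_4(v).
$$
In $\PP(1,1,1,1,2)$, with coordinates $(v,w_1,w_2)$, consider the scheme
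$\Lambda_P$ given by
$$
2w_0w_1=F_1,\quad w_1^2+2w_0w_2=F_2,\quad 2w_1w_2=F_3,\quad w_2^2=F_4 .
$$
The first equation defines the tangent space $T_PX$. For a plane
$\Pi\subset T_PX$, let $\lambda(P,\Pi)\le\infty$ be the length of the subscheme
of $\Lambda_P$ given by $(v,w_1)\in\Pi$. This function is upper semicontinuous
in $(X,P,\Pi)$.

If $w_0\ne0$, we eliminate $w_1,w_2$ and get
$\Lambda_P=\{f_3=f_4=0\}\subset\PP^2$. For $f_3\ne0$, the inequality
$\lambda(P,\Pi)\ge3$ then says exactly that the flag $(P,S)$ with $T_PS=\Pi$ is
special. The planes $\Pi$ form a proper family, so every point of $\mathcal D$
admits a plane with $\lambda\ge3$.

Now let $w_0=0$, with $p$ a general point of $B$. The surface $B$ is not ruled,
so $p$ is neither parabolic nor a flecnode (the latter by the theorem of Monge,
Salmon and Cayley). This means that $F_2$ is non-degenerate on $\{F_1=0\}$, and
that $F_1=F_2=F_3=0$ only for $v=0$. Hence $w_1\ne0$ on $\Lambda_P$, and
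$w_2=F_3/2w_1$. Thus $\Lambda_P$ embeds into the smooth conic
$\{w_1^2=F_2\}\subset\PP(T_PX)$, and $\lambda(P,\Pi)\le2$ for all $\Pi$.

So $\mathcal D\cap X$ does not contain the ramification divisor, and it must
contain another surface. A general point of that surface has $w_0\ne0$ and, by
lemma \ref{f3}, $f_3\ne0$. It therefore belongs to a special flag. \qed

\section{Constructing del Pezzo fibrations.}
\label{sec3}

Consider the equation (\ref{X_eq}) of a smooth $X$ in one of two situations.
\begin{itemize}
\item[\it A).] It has the form (\ref{II_eq}). We put $r=2$.
\item[\it B).] We have $f\in N_3$, and the coefficients of $x_0x_2^3$ and
$x_1^3x_3$ in $f$ are non-zero. We put $r=3$.
\end{itemize}
In both cases, all monomials of $f$ have weight at least $2r$ for the weights
$(0,1,r-1,r)$. The coefficient $\alpha$ of $x_0^2$ in $q$ is non-zero, because
$X$ is smooth at $(1:0:0:0:0)$.

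Put $S=\{x_3=0\}$, $t=u/x_3^2$ and $K=\CC(t)$. Let $\Sigma$ be the surface over
$K$ given by
\begin{equation}
\label{Sigma_eq}
t^2e^{2r}+t\,q(x_0,ex_1,e^{r-1}x_2,e^r)+e^{-2r}f(x_0,ex_1,e^{r-1}x_2,e^r)=0 .
\end{equation}
It is a hypersurface of degree $2r$ in $\PP(1,1,r-1,r)$, with coordinates
$e,x_2,x_1,x_0$. Setting $e=1$, we see that $\Sigma\setminus\{e=0\}$ is the
generic fiber of $t:X\setminus S\to{\mathbb A}^1$.

\begin{proposition}
\label{dP}
The surface $\Sigma$ is a smooth del Pezzo surface of Picard rank 1 over $K$.
Its degree is 2 in the case A) and 1 in the case B). Consequently, $X$ is
birational to a Mori fibration over $\PP^1$ with generic fiber $\Sigma$.
\end{proposition}
\noindent{\bf Proof.} Outside $\{e=0\}$, the surface is smooth by generic
smoothness. For the same reason, the derivative of (\ref{Sigma_eq}) with respect
to $t$ vanishes at every singular point of the affine cone over $\Sigma$. On
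$\{e=0\}$, this derivative is $\alpha x_0^2$. So we need only check the points
with $e=x_0=0$ and the singular points of the ambient space.

\smallskip

\noindent{\it The case A).} The equation is
\begin{equation}
\label{dP2_eq}
tx_0^2+x_0h+g+te^2k+t^2e^4=0,
\end{equation}
where $h,g,k$ are evaluated at $(x_1,x_2,e)$. This surface misses the singular
point of $\PP(1,1,1,2)$. At a singular point with $e=x_0=0$ we would have $h=0$
and $dg=0$. Then $d(eh)=dg=0$, contrary to lemma \ref{f3}. The same lemma gives
$\bar g\ne0$.

\smallskip

\noindent{\it The case B).} On $\{e=0\}$, the equation becomes
$$
(\alpha t+\beta)x_0^2+\gamma_1x_0x_2^3+\gamma_2x_0x_1x_2+
x_1^2(\gamma_3x_2^2+\gamma_4x_1)=0,\qquad\gamma_1\gamma_4\ne0 .
$$
Thus $\Sigma$ misses both singular points of $\PP(1,1,2,3)$. At a singular point
with $x_0=0$, the last summand would have a multiple zero, so $x_1=0$. But there
the derivative with respect to $x_0$ is $\gamma_1x_2^3\ne0$.

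\smallskip

So $\Sigma$ is a smooth quartic in $\PP(1,1,1,2)$ or a smooth sextic in
$\PP(1,1,2,3)$. Since $S$ generates $\Pic(X)$, we have $\Cl(X\setminus S)=0$,
and hence $\Cl(\Sigma\setminus\{e=0\})=0$. The curve $\{e=0\}$ has the equation
$\alpha tx_0^2+\varphi=0$, where $\varphi$ has complex coefficients and is not
divisible by $x_0$. By Gauss's lemma, it is irreducible over $K$. Therefore it
generates $\Pic(\Sigma)$.

Finally, take a smooth projective model over $\PP^1$ with generic fiber $\Sigma$
and run the minimal model program over $\PP^1$. As $\Sigma$ has Picard rank 1,
the generic fiber does not change, and the result is a Mori fibration over
$\PP^1$. \qed

\medskip

\noindent{\bf Example.} The smooth double solid
$u^2+ux_0^2+x_0x_2^3+x_1^3x_3+x_3^4=0$ falls under the case B). Here $\Sigma$ is
the sextic $tx_0^2+x_0x_2^3+x_1^3+(t^2+1)e^6=0$.

\section{Distinguishing the fibrations.}
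\label{sec4}

We use the following part of the classification of two-dimensional Sarkisov
links \cite[Theorem 2.6]{Isk}.

\begin{theorem}
\label{rigid}
Let $\Sigma$ be a smooth del Pezzo surface of Picard rank 1 over a field $K$ of
characteristic 0. If $K_\Sigma^2=1$, no link starts from $\Sigma$. If
$K_\Sigma^2=2$, the links starting from $\Sigma$ are the Bertini involutions
centered at those $K$-points whose blow-up is a del Pezzo surface. In both
cases, every Mori fibration over $K$ that is birational to $\Sigma$ is
isomorphic to $\Sigma$.
\end{theorem}

In degree 2, it follows that the branch curve of the anticanonical double cover
$\Sigma\to\PP^2_K$ is an invariant of the Mori structure. Its function field is
that of a complex surface. For (\ref{dP2_eq}), the branch curve is
$$
\Phi_t(x_1,x_2,e)=h^2-4t(g+te^2k+t^2e^4)=0 .
$$
Comparing the charts $e=1$ and $x_3=1$, we see that the corresponding surface is
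birational to the sextic
\begin{equation}
\label{R_eq}
R=\{f_3^2=4u(g+uk+u^2)\}\subset\PP(1,1,1,2),\qquad f_3=x_3h,
\end{equation}
with coordinates $x_1,x_2,x_3,u$ and with $t=u/x_3^2$.

\begin{lemma}
\label{R}
For every flag of type II, the surface $R$ has only Du Val singularities, and
$K_R=\OO_R(1)$. In particular, $R$ is of general type, and its homogeneous
coordinate ring is its canonical ring.
\end{lemma}
\noindent{\bf Proof.} The surface misses the singular point of $\PP(1,1,1,2)$.
For $u\ne0$, the equation (\ref{II_eq}) is equivalent to
$$
(2ux_0+f_3)^2=f_3^2-4u(g+uk+u^2),
$$
and $2ux_0+f_3$ can replace $x_0$ as a coordinate. Since $X$ is smooth, $R$ is
smooth where $u\ne0$. A singular point with $u=0$ satisfies $f_3=g=0$. By lemma
\ref{f3}, there are finitely many such points.

At such a point, the quadratic part of the equation is, up to sign,
$$
4ku^2+4u\,dg-(df_3)^2 .
$$
Suppose that it is a square. Then $dg=-\xi\,df_3$ for some $\xi$ with
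$\xi^2=-k$, and $X$ is singular at the corresponding point with $x_0=\xi$ and
$u=0$. So the quadratic part has rank at least 2, and the singularity is of type
$A_n$. The remaining claims follow from adjunction. \qed

\begin{proposition}
\label{nonclass}
The Mori structures of proposition \ref{dP} are not classical.
\end{proposition}
\noindent{\bf Proof.} Let $L\subset\PP^3$ be a line. If $L\not\subset B$, a
general plane through $L$ cuts $B$ in a smooth curve. If $L\subset B$, it cuts
$B$ in $L$ and a smooth cubic transversal to $L$. So the generic member of the
pencil on $X$ is a del Pezzo surface of degree 2 with at most nodes. Let
$\Sigma_L$ be its minimal resolution; then $K_{\Sigma_L}^2=2$.

Suppose that $\Sigma_L$ is birational to $\Sigma$ for some identification of the
bases. By theorem \ref{rigid}, the minimal model program for $\Sigma_L$ ends
with $\Sigma$. Each contraction increases $K^2$. Hence we are in the case A),
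and $\Sigma_L\cong\Sigma$. The branch curve of $\Sigma_L$ has the function field
$\CC(B)$, so the $K3$ surface $B$ is birational to $R$. This contradicts lemma
\ref{R}. \qed

\begin{proposition}
\label{finII}
If two flags of type II give the same Mori structure, then they differ by an
automorphism of $X$.
\end{proposition}
\noindent{\bf Proof.} Denote the data of the second flag by primes. By theorem
\ref{rigid}, there is a birational map $R\dashrightarrow R'$ that takes the
pencil $\langle u,x_3^2\rangle$ to $\langle u',x_3'^2\rangle$. By lemma \ref{R},
it comes from an isomorphism of the graded coordinate rings. Thus
$x_1',x_2',x_3'$ are linear forms in $x_1,x_2,x_3$. As the pencils correspond,
$x_3'$ is proportional to $x_3$, and after a weighted rescaling we have
$u'=u-cx_3^2$ with $c\in\CC$. The two equations (\ref{R_eq}) then coincide.

Putting $u=cx_3^2$ in them gives $x_3^2\,\Phi_c(x_1,x_2,x_3)=(x_3'h')^2$. So
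$\Phi_c$ is a square. Suppose that $c\ne0$. The substitution
$u\mapsto u+cx_3^2$ in (\ref{II_eq}) gives an equation of the form
(\ref{X_eq}), with
$$
f=\frac1{4c}\left((2cx_0x_3+h)^2-\Phi_c\right).
$$
This $f$ is reducible, contrary to lemma \ref{isol}. Hence $c=0$, and so
$k'=k$, $g'=g$ and $f_3'=\pm f_3$. Putting $x_0'=\pm x_0$, we obtain an
automorphism of $X$ that takes the first flag to the second. \qed

\section{Constructing Fano models.}
\label{sec5}

Let $(P,S)$ be a flag of type I on a smooth $X$, with the equation
(\ref{I_eq}). Smoothness has two consequences on the line
$\{x_3=0\}\subset\PP^2$:
\begin{gather}
\bar a,\ \bar k,\ \bar b\ \text{ have no common zero};\label{c1}\\
\text{there is no point of this line with } b=0 \text{ and } da=0.\label{c2}
\end{gather}
Indeed, a common zero in (\ref{c1}) gives a singular point of $X$ with
$x_0=x_3=u=0$, and (\ref{c2}) follows from lemma \ref{f3}.

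Take $\PP(1,1,1,1,1,2)$ with coordinates $x_1,x_2,e,u,z,y$, where $y$ has weight
2. Define $Z$ by the equations
\begin{align*}
G_1&=uy+uel+a+ze^2=0,\\
G_2&=zy-eu^2-uk-b=0,
\end{align*}
where $l,k,a,b$ are evaluated at $(x_1,x_2,e)$. Put $E=Z\cap\{e=0\}$, and let
$p_y,p_z\in Z$ be the coordinate points of $y$ and $z$. Setting $e=1$ and
eliminating $z$ gives (\ref{I_eq}) with $x_3=1$ and $x_0=y$. Thus
\begin{equation}
\label{open}
Z\setminus E\cong X\setminus S .
\end{equation}

\begin{proposition}
\label{Fano}
The variety $Z$ is a $\QQ$-factorial terminal Fano threefold with
$\Cl(Z)=\ZZ K_Z$ and $(-K_Z)^3=9/2$. Its singular points are $p_y$, of type
$\frac12(1,1,1)$, and $p_z$, of type $cD$ or $cE_6$. If $\bar a$ is square-free,
then $p_z$ is of type $cD_4$.
\end{proposition}
\noindent{\bf Proof.} The equations of $E$ are $uy+\bar a=0$ and
$zy=u\bar k+\bar b$. Its part $\{y\ne0\}$ is isomorphic to $\CC^2/\pm1$. By
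(\ref{c1}), its part $\{y=0\}$ is a curve. Every component of $E$ has dimension
at least 2, and every component of $Z$ has dimension at least 3. Hence $E$ is an
irreducible, generically reduced surface, and $Z$ is an irreducible complete
intersection.

By (\ref{open}), the singular points of $Z$ lie on $E$. Where $e=0$ and $y\ne0$,
the Jacobian determinant with respect to $u,z$ is $y^2$. So the only singular
point there is $p_y$, of type $\frac12(1,1,1)$. Where $e=y=0$, we have
\begin{align*}
dG_1&=u\,dy+ul\,de+da,\\
dG_2&=z\,dy-u^2de-k\,du-u\,dk-db .
\end{align*}
If $x_1=x_2=0$ and $u\ne0$, these are independent. If $(x_1,x_2)\ne(0,0)$, then
$a=uk+b=0$, so $k\ne0$ by (\ref{c1}). The differentials can then be dependent
only if $dG_1=0$. This gives $u=0$, $da=0$ and $b=0$, contrary to (\ref{c2}).
Only the point $p_z$ remains.

Near $p_z$, put $z=1$ and eliminate $y$. We get the isolated hypersurface
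singularity
\begin{equation}
\label{pz}
e^2+eul+a+eu^3+u^2k+ub=0 .
\end{equation}
Write $a=\bar a+ea_1(x_1,x_2)+e^2(\ldots)$. Completing the square in $e$ gives
$$
e^2+\bar a+\varphi_4+(\text{terms of degree}\ge5)=0,\qquad
\varphi_4=u^2\bar k+u\bar b-\tfrac14(u\bar l+a_1)^2 .
$$
If $\bar a$ is not a cube, this is a $cD$ point, and it is $cD_4$ when $\bar a$
is square-free. Otherwise we may assume that $\bar a=x_2^3$. If $\varphi_4$
vanished identically for $x_2=0$, we would get $a_1(1,0)=0$ and then
$\bar b(1,0)=0$, contrary to (\ref{c2}). So the point is $cE_6$. Isolated $cDV$
points are terminal \cite{Reid}.

Thus $Z$ is normal and terminal. By (\ref{open}), we have
$\Cl(Z\setminus E)=0$, so $\Cl(Z)$ is generated by the ample $\QQ$-Cartier
divisor $E\in|\OO_Z(1)|$. Adjunction gives $-K_Z=\OO_Z(1)$ and $(-K_Z)^3=9/2$.
\qed

\begin{proposition}
\label{finI}
Only finitely many flags of type I on $X$ give a variety isomorphic to a given
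$Z$.
\end{proposition}
\noindent{\bf Proof.} First, $Z$ determines $E$. Indeed, $p_z$ is its only
Gorenstein singular point. The sections of $-K_Z$ that vanish at $p_z$ are
spanned by $x_1,x_2,e,u$, and they map isomorphically onto the cotangent space
at $p_z$. By (\ref{pz}), the tangent cone is $\{e^2=0\}$.

Next, consider the valuation $\nu=\ord_S$ of $\CC(X)=\CC(Z)$. Under
(\ref{open}), the functions $x_i/e$, $y/e^2$, $u/e$, $z/e$ on $Z$ become
$$
\frac{x_i}{x_3},\qquad\frac{x_0}{x_3},\qquad\frac u{x_3^2},\qquad
-\frac{ux_0+ul+a}{x_3^3}
$$
on $X$. None of the numerators vanishes identically on the irreducible quartic
$S\subset\PP(1,1,1,2)$. So $\nu$ takes the values $-1,-1,-2,-3$ on these
functions. Hence $\nu$ is centered at $p_z$, and $\nu(e/z)=3$.

Let $\Omega$ be a rational 3-form with the divisor $-2S$ on $X$. Its divisor on
$Z$ is a multiple of $E$, so it equals $-E$. Thus $(e/z)\Omega$ generates the
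canonical sheaf at $p_z$, and $\nu$ has the discrepancy $3-2=1$ over $Z$. There
are only finitely many valuations with this center and discrepancy. To see this,
take a resolution on which the preimage of $p_z$ is a divisor. Every divisor
over $p_z$ that does not appear on it has discrepancy at least 2.

Finally, suppose that two flags give isomorphic triples $(Z,E,\nu)$. We obtain a
birational automorphism of $X$ that maps $X\setminus S$ isomorphically onto
$X\setminus S'$ and takes $S$ to $S'$. It is an isomorphism in codimension 1,
and hence is biregular. It takes $P$ to $P'$, because the formulas above show
that $P$ is the center of $\ord_E$ on $X$. As $\Aut(X)$ is finite, we are done.
\qed

\section{Birational automorphisms.}
\label{sec6}

We need the following facts on the Sarkisov program
(\cite[\S\S3--4]{BLZ}; there is a summary in \cite[\S2]{BY}). Sarkisov links
correspond to {\it rank 2 fibrations} $Y\to C$. The groupoid of birational maps
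between the Mori fibrations birational to $X$ is generated by links and
isomorphisms. Apart from the trivial ones, its relations are generated by the
{\it elementary relations}. Each of these is attached to a {\it rank 3
fibration} $T\to C_0$. It is a closed chain of links whose fibrations $Y\to C$
admit compatible contractions $T\dashrightarrow Y$ and $C\to C_0$, the first of
them birational. If $C_0$ is a point, then $T$ is isomorphic in codimension 1 to
a terminal weak Fano threefold. If the base of a rank 2 or rank 3 fibration is a
curve, then its generic fiber is a del Pezzo surface.

Fix a flag of type II, the corresponding surface $\Sigma$ over $K=\CC(t)$, and a
Mori fibration $W\to\PP^1$ with generic fiber $\Sigma$. Let $\sigma\in\Sigma(K)$
be a point whose blow-up $\Sigma_\sigma$ is a del Pezzo surface. We say that a
link $Y\to C$ has {\it type $\sigma$} if its generic fiber is isomorphic to
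$\Sigma_\sigma$ for some identification $C\cong\PP^1$. Let $n(\sigma)$ be the
number of points of $\PP^1$ at which $\Sigma_\sigma$ does not extend to a smooth
family of del Pezzo surfaces.

\begin{lemma}
\label{unb}
The numbers $n(\sigma)$ are unbounded.
\end{lemma}
\noindent{\bf Proof.} Take smooth fibers $W_0,\ldots,W_n$. Choose a general
point of $W_0$, and a point on a $(-1)$-curve in each of $W_1,\ldots,W_n$. There
is a section $\sigma$ through these points \cite[IV.6.8, IV.6.10]{Kol}. The
choice in $W_0$ ensures that $\Sigma_\sigma$ is a del Pezzo surface.

Suppose that $\Sigma_\sigma$ extends to a smooth family of del Pezzo surfaces at
the point under $W_i$, where $i\ge1$. The closure of the exceptional curve is a
family of $(-1)$-curves. Contracting it gives a smooth del Pezzo model of
$\Sigma$. Such a model is unique, because it is recovered from the smooth model
of the branch curve, which has genus 3. So the blow-up of the chosen point of
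$W_i$ is a del Pezzo surface. This is impossible, since it contains a
$(-2)$-curve. Thus $n(\sigma)\ge n$. \qed

\begin{lemma}
\label{rel}
There is a number $n_0$ with the following property. Suppose that an elementary
relation contains a link of type $\sigma$ with $n(\sigma)>n_0$. Then it contains
an even number of links of type $\sigma$, and all its other links have generic
fibers of degree 2.
\end{lemma}
\noindent{\bf Proof.} Let $Y\to\PP^1$ be the link and $T\to C_0$ the rank 3
fibration.

\smallskip

\noindent{\it The case where $C_0$ is a point.} On a weak Fano model of $T$,
take a general member $M$ of a free system $|-mK|$ with $m\ge2$. Let $\Delta$ be
the transform of $\frac1mM$ on $Y$. Then $K_Y+\Delta\sim_\QQ0$, and $(Y,\Delta)$
is $\frac12$-lc. For general fibers $Y_1,Y_2$, the pair
$\left(Y,\Delta+\frac12(Y_1+Y_2)\right)$ is still $\frac12$-lc. Its log
canonical class is the pull-back of $\OO_{\PP^1}(1)$, and $-K_Y$ is big over
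$\PP^1$. So it is a $(3,2,\frac12)$-Fano type fibration in the sense of
\cite{Bir}.

By \cite[Theorem 1.3]{Bir}, the total spaces of such fibrations, together with
any part of the boundary whose coefficients are at least $\frac12$, form a
bounded family. Hence the pairs $(Y,Y_1+Y_2)$ are bounded, and so are the graphs
of the morphisms $Y\to\PP^1$. The number of fibers that are not smooth del Pezzo
surfaces is therefore at most some constant $n_0$. For $n(\sigma)>n_0$, this
case does not occur.

\smallskip

\noindent{\it The case $C_0=\PP^1$.} The generic fiber of $T$ is a del Pezzo
surface with a birational morphism onto $\Sigma_\sigma$. As $\Sigma_\sigma$ has
degree 1, the two surfaces coincide. The two extremal contractions of
$\Sigma_\sigma$ are exchanged by its Bertini involution, so both lead to
surfaces of degree 2 and Picard rank 1. The generic fiber of each Mori fibration
in the chain is given by one of these two contractions. A link of the chain
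either has generic fiber $\Sigma_\sigma$ and changes the contraction, or has
generic fiber of degree 2 and keeps it. The chain is closed, so the number of
changes is even. \qed

\medskip

Choose $\sigma_1,\sigma_2,\ldots$ with $n_0<n(\sigma_1)<n(\sigma_2)<\ldots$. Let
$\Gamma$ be the free product of groups of order 2 with generators
$s_1,s_2,\ldots$. Send each link of type $\sigma_i$ to $s_i$, and send all other
links and all isomorphisms to 1. By lemma \ref{rel}, this defines a homomorphism
$\theta$ from our groupoid to $\Gamma$.

\begin{proposition}
\label{theta}
We have $\theta(\Bir(X))=\Gamma$ and $\theta(G)=1$.
\end{proposition}
\noindent{\bf Proof.} We first check that a non-empty chain of Bertini links of
$\Sigma$, in which no link is followed by its inverse, never composes to an
isomorphism. A Bertini link takes a mobile system in $|-nK_\Sigma|$ with
multiplicity $m$ at its center to a system with $n'=3n-2m$, and with
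multiplicity $m'=4n-3m$ at the center of the inverse link. If $m<n$, then
$m'>n'>n$. The self-intersection is $2n'^2$, so the multiplicity at every other
point is less than $n'$. Starting from $|-K_\Sigma|$, the degree therefore grows
at each step.

Let $\beta_i\in\Bir(W)$ be the Bertini involution centered at $\sigma_i$.
Decompose it by the Sarkisov program over $\PP^1$ \cite{Corti}. On the generic
fibers, each link induces an isomorphism or a Bertini link. Links of the first
kind are sent to 1. By the previous paragraph, the chain of Bertini links
reduces to the single link centered at $\sigma_i$ by cancelling adjacent inverse
pairs. These cancellations do not change its image in $\Gamma$. So
$\theta(\beta_i)=s_i$ and $\theta(\Bir(W))=\Gamma$. The group $\theta(\Bir(X))$
is conjugate to $\theta(\Bir(W))$, so it also equals $\Gamma$.

A link from $X$ to itself has a point as its base, so it is sent to 1. A map
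that preserves a pencil in $|H|$ is conjugate to a birational automorphism of a
Mori model of this pencil. After twisting the target by an automorphism of the
base, we can decompose it into links over the base of the pencil. By proposition
\ref{nonclass}, none of these links has type $\sigma_i$. Thus $\theta(G)=1$.
\qed

\section{Conclusion.}
\label{sec7}

\noindent{\bf Proof of theorem \ref{main1}.} Let $X$ be any smooth quartic
double solid. A flag of type I gives a Fano model $Z$ by proposition
\ref{Fano}. It is singular, and hence not classical. A flag of type II gives a
non-classical fibration of degree 2 by propositions \ref{dP} and
\ref{nonclass}. By propositions \ref{finII} and \ref{finI}, the resulting map
from special flags to $\MS(X)$ has finite fibers. The first assertion now
follows from proposition \ref{every}, and i) and ii) follow from corollary
\ref{count}. By proposition \ref{dom} for $N_3$, a general $X$ has an equation
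as in the case B) of section \ref{sec3}. So proposition \ref{dP} gives iii).
\qed

\medskip

\noindent{\bf Proof of theorem \ref{main2}.} A general $X$ has a flag of type
II by corollary \ref{count}. Apply proposition \ref{theta}. \qed

\medskip

The examples also show where the argument of \cite{Grin} stops working in
degree 2. There, one excludes the infinitely near maximal singularities over
points. Our pencils $\langle u,x_3^2\rangle\subset|-K_X|$ have multiplicity at
most 1 along every curve, by lemma \ref{isol}, and multiplicity 2 at the point
$(1:0:0:0:0)$. So neither a curve nor this point is a maximal subvariety. But
the weighted blow-up of this point with weights $(1,r-1,r)$ has discrepancy
$2r-1$, and the pencil vanishes to order $2r$ along its exceptional divisor.
Thus maximal singularities with weights $(1,1,2)$ and $(1,2,3)$ occur on a
general quartic double solid, and any complete description of $\MS(X)$ has to
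account for them.

\end{document}
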